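\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\title[Kakeya estimates for arbitrary velocity measures]{Kinetic transport and Kakeya estimates\\ for arbitrary velocity measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every velocity distribution and in every dimension, how concentrated the density of a solution of the kinetic transport equation can be. Up to a logarithmic factor, each space-time $L^q$ norm is largest when all particles start at the same point. This follows from a rearrangement inequality: for every $q\geq 1$, the $L^q$ norm of a sum of indicator functions of tubes in $\R^n$ is essentially maximised by centring the tubes at the origin. No hypothesis is made on their directions. We deduce the norm of the Kakeya maximal operator from $L^p$ to $L^b(\mu)$, up to logarithms, for every measure $\mu$ on directions; Lebesgue measure gives the Kakeya maximal theorem. The rearrangement inequality also holds for boxes with two long sides, and hence for all symmetric convex bodies in $\R^3$, but can fail by a power for boxes with three long sides. The proof is based on a product property for quaternionic plurisubharmonic functions.
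\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spatial density of a solution of the kinetic transport equation
\[
(\partial_t+v\cdot\nabla_x)F=0,\qquad F|_{t=0}=f,
\]
with $x\in\R^d$, $d\geq1$, and $v$ in the closed unit ball $V\subset\R^d$. For a finite measure $f$ on $\R^d\times V$, the density $\rho f(\cdot,t)$ is the image of $f$ under $(x,v)\mapsto x+tv$. When $f$ has the form $f(x,v)\dd x\dd\mu(v)$, this is the velocity average
\[
\rho f(x,t)=\int_V f(x-tv,v)\dd\mu(v).
\]
One would like to read off the regularity of $\rho f$ from the measure $\mu$. For data in $L^2$ this is a question in Fourier analysis \cite{GLPS}, and the duality principle of Bennett, Bez, Guti\'errez and Lee \cite{BBGL} identifies the Fourier multiplier which governs it. As is emphasised in \cite{BBGL}, the operator $\rho$ is dual to an $X$-ray transform, so that other classes of data lead to problems of Kakeya type. We solve this problem, for every $\mu$, for data which are only assumed to have finite mass in the spatial variable.

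For dyadic $\delta\in(0,\frac12]$ and a positive measure $f$, let
\[
\rho_\delta f(x,t)=\delta^{-d}f\big(\{(y,v):|x-y-tv|\leq\delta\}\big),\qquad (x,t)\in\R^d\times[0,1],
\]
be the density at resolution $\delta$. The \emph{point source} $f_\mu$ is the product of the Dirac mass at $x=0$ with $\mu$. We write $\mathcal{Q}_\theta$ for the family of dyadic cubes of side $\theta$, and $A\lessapprox B$ for $A\leq C(\log\frac1\delta)^CB$. Sums and maxima in $\theta$ are taken over dyadic numbers.

\begin{theorem}\label{t:kinetic}
Let $1\leq q<\infty$, and let $f$ be a finite positive measure on $\R^d\times V$ with velocity marginal $\mu$. Then
\begin{equation}\label{e:kinetic}
\|\rho_\delta f\|_{L^q}\lessapprox\|\rho_\delta f_\mu\|_{L^q}\sim\delta^{-d/q'}\bigg(\sum_{\delta\leq\theta\leq1}\frac{\delta}{\theta}\sum_{Q\in\mathcal{Q}_\theta}\mu(Q)^q\bigg)^{1/q},
\end{equation}
with constants independent of $f$ and $\mu$.
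\end{theorem}

To illustrate this in terms of Sobolev spaces, call $\mu$ \emph{$\alpha$-dimensional} if $\mu(B(v,\theta))\lesssim\theta^\alpha$ for all $v$ and $\theta$. Call it \emph{$\alpha$-regular} if, in addition, it is nonzero and the reverse inequality holds for $v\in\operatorname{supp}\mu$ and $\theta\leq1$. Consider the estimate
\begin{equation}\label{e:sobolev}
\|(1-\Delta_x)^{s/2}\rho f\|_{L^q_t([0,1];L^r_x)}\lesssim\|f\|_{L^{1+1/\alpha}_v(\mu;L^1_x)}
\end{equation}
and the threshold
\[
s^*=\min\Big\{\frac1q,\frac{\alpha}{r'},\frac{\alpha}{1+\alpha}\Big\}-\frac{d}{r'}.
\]

\begin{theorem}\label{t:sobolev}
Let $0<\alpha\leq d$, $q,r\in[1,\infty]$ and $s<0$.
\begin{enumerate}
\item If $\mu$ is $\alpha$-dimensional and $s<s^*$, then \eqref{e:sobolev} holds.
\item If $\mu$ is $\alpha$-regular and $s>s^*$, then \eqref{e:sobolev} fails.
\end{enumerate}
\end{theorem}

Both theorems come from a geometric inequality, which is our principal result. A rectangular box in $\R^n$, of any orientation, is called a \emph{tube} if at most one of its $n$ side lengths exceeds the smallest, and a \emph{plank} if at most two do. We write $K^0$ for the translate of $K$ which is centred at the origin.

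\begin{theorem}\label{t:centring}
Let $n\geq2$ and $0<\delta\leq\frac12$.
\begin{enumerate}
\item Let $(K_j)$ be a countable family of planks in $\R^n$ with side lengths in $[\delta,1]$, and let $c_j\geq0$. Then, for all $1\leq q\leq\infty$,
\begin{equation}\label{e:centring}
\Big\|\sum_jc_j\mathbf{1}_{K_j}\Big\|_{L^q}\leq C_n\Big(\log\frac1\delta\Big)^{n+6}\Big\|\sum_jc_j\mathbf{1}_{K_j^0}\Big\|_{L^q}.
\end{equation}
\item For $1<q<2$, a positive power of $\log\frac1\delta$ is necessary in \eqref{e:centring}, even for tubes. If $n\geq8$ and $q=\frac74$, then \eqref{e:centring} fails by a power of $\delta$ for boxes of dimensions $1\times1\times1\times\delta\times\dots\times\delta$.
\end{enumerate}
\end{theorem}

When $q$ is an integer, \eqref{e:centring} holds with constant $1$ for all symmetric convex bodies: expand the power and apply the Brunn--Minkowski inequality to each intersection. Bennett, Carbery and Tao \cite{BCT}, whose proof of the multilinear Kakeya inequality slides tubes towards the origin, asked about such a comparison for tubes and general $q$. The case of $\delta$-tubes with $\delta$-separated directions and $q=\frac{n}{n-1}$ is the Kakeya maximal conjecture.

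For general directions we obtain the following bounds on the Kakeya maximal operator
\[
\mathcal{K}_\delta g(v)=\sup_{y\in\R^d}\delta^{-d}\int_0^1\int_{|x-y-tv|\leq\delta}|g(x,t)|\dd x\dd t .
\]

\begin{theorem}\label{t:maximal}
Let $\mu$ be a finite positive measure on $V$, let $1<p<\infty$ and $1\leq b<\infty$, and set $\frac1m=\max\{\frac1b-\frac1p,0\}$. Then
\[
\mathbf{K}\lesssim\|\mathcal{K}_\delta\|_{L^p(\R^{d+1})\to L^b(\mu)}\lessapprox\mathbf{K},
\]
with constants independent of $\mu$, where
\[
\mathbf{K}=\delta^{-d/p}\max_{\delta\leq\theta\leq1}\Big(\frac\delta\theta\Big)^{1/p'}\big\|(\mu(Q)^{1/b})_{Q\in\mathcal{Q}_\theta}\big\|_{\ell^m}.
\]
In particular, if $\mu$ is $\alpha$-dimensional with $0<\alpha\leq d$, then
\begin{equation}\label{e:frostman}
\|\mathcal{K}_\delta g\|_{L^{1+\alpha}(\mu)}\lessapprox\delta^{-\frac{d-\alpha}{1+\alpha}}\|g\|_{L^{1+\alpha}}.
\end{equation}
\end{theorem}

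In the plane ($d=1$) these questions yield to $L^2$ methods. There \eqref{e:frostman} is due to Orponen and Roy \cite[Theorem 1.7]{OR}, with an argument of Rogers. Liu, Chen and Zhang \cite{LCZ} recently computed the planar norms for arbitrary $\mu$ up to constants, and proved a planar centring inequality for $q\geq2$ with no logarithm. Their paper is the closest antecedent of ours, and for $d=1$ their bounds are more precise.

In higher dimensions even Lebesgue measure was understood only recently. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$. OpenAI proved the maximal conjecture in $\R^3$ \cite{OAI1}, and then in all dimensions as a consequence of the local smoothing conjecture \cite{OAI2}; see the exposition by X.~Wang \cite{XW}. Up to the form of the loss, this is the case $\alpha=d$ of \eqref{e:frostman}. For fractal sets of directions, Venieri \cite{Ven} adapted the bush and hairbrush arguments, and Gauvan \cite{Gau} showed that the Kakeya maximal estimate implies a version for $\alpha$-dimensional measures. The bound which transfers in this way is on $L^{d+1}$, whereas \eqref{e:frostman} is at the critical exponent $1+\alpha$. To our knowledge, Theorems \ref{t:kinetic} and \ref{t:maximal} are new for every $d\geq2$, and Theorem \ref{t:centring} for every $n\geq3$.

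From \cite{OAI2}, as presented in \cite{XW}, we take an essential idea: to attach two auxiliary real variables to each coordinate, and to use the quaternionic Monge--Amp\`ere operator in the enlarged space. We use none of the results of those papers, and in particular we do not assume the Kakeya maximal theorem. The argument there follows an energy from one fibre to the next. We instead associate a single potential to a set, and obtain a rearrangement of the set from the behaviour of this potential far away. This is analogous to the passage to the top-degree part of a polynomial in Dvir's argument \cite{Dvir}. A product property (Proposition \ref{p:product}) then shows that the sublevel sets of the potential are thick around each line or plane, and it is this thickness which allows the directions to be arbitrary.

\section{Overview and organisation}

\subsection*{Section \ref{s:pre}} We fix notation and collect the facts that we need about the quaternionic Hessian.

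\subsection*{Section \ref{s:pot}} We construct the potential of a finite set, bound the measure of its sublevel sets, and prove the product property. Each step has a model in complex pluripotential theory: the translation argument of Bedford and Taylor \cite{BT}, the iterated integration by parts of B\l ocki \cite{B1}, and the product formula for extremal functions (see \cite{B2}), respectively.

\subsection*{Section \ref{s:centring}} We prove Theorem \ref{t:centring}. A reader interested only in tubes, which suffice for the other three theorems, may omit the case $k=2$ of Lemma \ref{l:barrier}.

\subsection*{Section \ref{s:kinetic}} We deduce Theorems \ref{t:kinetic}, \ref{t:sobolev} and \ref{t:maximal}.

\subsection*{Section \ref{s:further}} We record two consequences of the estimate for planks, and some questions which remain open.

\section{Notation and preliminaries}\label{s:pre}

\subsection{Notation}
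The constants implicit in $\lesssim$ and $\sim$ may depend on the dimension, the exponents and, where relevant, the constants in the definition of an $\alpha$-dimensional or $\alpha$-regular measure. Balls $B(y,r)$ are closed, and $|E|$ is Lebesgue measure.

Let $e_1,e_2,e_3$ be the imaginary units of the quaternions $\mathbb{H}$, and let
\[
\Y_m=(\operatorname{Im}\mathbb{H})^m\cong\R^{3m},
\]
with coordinates $y_j=y_{j1}e_1+y_{j2}e_2+y_{j3}e_3$. We regard $\R^m$ as a subspace of $\Y_m$ by means of $x\mapsto xe_1$, and call its points \emph{real}. Real $m\times m$ matrices act on $\Y_m$ by multiplication. An \emph{axial rotation} is a map $y\mapsto\omega y\bar\omega$ with $\omega=\cos\phi+e_1\sin\phi$. It rotates every $y_j$ about the $e_1$-axis through the same angle, and fixes all real points.

\subsection{Preliminary observations}
A quaternionic $m\times m$ matrix $X$ is \emph{hyperhermitian} if $X=X^*$. We write $X\geq0$ if $\zeta^*X\zeta\geq0$ for all $\zeta\in\mathbb{H}^m$. We use the following linear algebra, for which see \cite[Section 1]{Al}. A hyperhermitian matrix is unitarily diagonalisable with real eigenvalues. Their product, the Moore determinant $\det X$, is a real homogeneous polynomial of degree $m$ in $X$, and
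\begin{equation}\label{e:moore}
\det(WXW^*)=\det X\,\det(WW^*)
\end{equation}
for every quaternionic $m\times m$ matrix $W$. For $m=2$ one has $\det X=X_{11}X_{22}-|X_{12}|^2$.

Let $\D$ be the symmetric real $m$-linear form with $\D(X,\dots,X)=\det X$. If $W$ has columns $\eta^1,\dots,\eta^m$, then \eqref{e:moore} with $X$ diagonal shows that
\begin{equation}\label{e:rankone}
m!\,\D(\eta^1\eta^{1*},\dots,\eta^m\eta^{m*})=\det(WW^*)\geq0.
\end{equation}
Every $X\geq0$ is a sum of matrices $\eta\eta^*$, so $\D$ is nonnegative when all of its arguments are.

For a real symmetric $3m\times3m$ matrix $S$, define the hyperhermitian matrix
\[
\mathcal{H}(S)_{jk}=\sum_{a,b=1}^3S_{ja,kb}\,e_a\bar e_b .
\]
Then $\mathcal{H}(\eta\otimes\eta)=\eta\eta^*$ for $\eta\in\Y_m$. Hence $\mathcal{H}$ preserves order, and $\mathcal{H}(I)=3I$. The \emph{quaternionic Hessian} of a real function $u$ on $\Y_m$ is $Hu=\mathcal{H}(D^2u)$. Its $j$th diagonal entry is the Laplacian of $u$ in $y_j\in\R^3$.

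We call a continuous function $u$ \emph{plurisubharmonic} (psh) if $\zeta^*(Hu)\zeta\geq0$ in the sense of distributions for every $\zeta\in\mathbb{H}^m$. This is a local property, and it implies that $u$ is subharmonic. It is preserved by sums, translations, mollification and locally uniform limits, and therefore also by freezing some of the variables $y_j$. By the chain rule, a smooth convex function of two psh functions which is nondecreasing in each argument is psh; by approximation, so is their maximum. Composition with an invertible real matrix $T$ or with an axial rotation also preserves the class. Indeed, $Hu$ is replaced by $T^{\mathsf t}(Hu)T$ or by $\bar\omega(Hu)\omega$, as one checks on the matrices $\eta\otimes\eta$.

The basic example is given by
\begin{equation}\label{e:fundamental}
H\big(-(\kappa^2+|y|^2)^{-1/2}\big)=3\,\frac{(\kappa^2+|y|^2)I-yy^*}{(\kappa^2+|y|^2)^{5/2}}.
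\end{equation}
This matrix is positive definite if $\kappa>0$. If $\kappa=0$ and $y\neq0$, it annihilates $y$ and so has determinant zero.

A function in $C^{1,1}_{\mathrm{loc}}$ has a second order Taylor expansion almost everywhere, and its pointwise and distributional Hessians agree. The following integration by parts formula is a version of one in \cite{Al}.

\begin{lemma}\label{l:parts}
If $u_0,\dots,u_m\in C^{1,1}_{\mathrm{loc}}(\Y_m)$ and $u_0$ has compact support, then
\[
\int u_0\,\D(Hu_1,Hu_2,\dots,Hu_m)=\int u_1\,\D(Hu_0,Hu_2,\dots,Hu_m).
\]
\end{lemma}

\begin{proof}
After cutting off and mollifying, we may assume that each $u_l$ lies in $C^\infty_c$. The expression $\D(Hu_1,\dots,Hu_m)$ is a multilinear form in the real Hessians with constant real coefficients. By Fourier inversion and \eqref{e:rankone}, the left-hand side is a constant multiple of
\[
\int_{\eta^0+\dots+\eta^m=0}\det(WW^*)\prod_{l=0}^m\widehat{u_l}(\eta^l),
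\]
where $W$ has columns $\eta^1,\dots,\eta^m$. The right-hand side is the same expression with the first column replaced by $\eta^0$. This replaces $W$ by $WT$, where $T$ is a real matrix of determinant $-1$, and by \eqref{e:moore} it does not change $\det(WW^*)$.
\end{proof}

\section{Potentials}\label{s:pot}

\subsection{The potential of a finite set}
In this subsection $\kappa\geq1$ is fixed, and constants may depend on it.

\begin{proposition}\label{p:envelope}
Let $P\subset\R^m$ be finite and nonempty, and let $A=\bigcup_{p\in P}B(p,2\kappa)\subset\Y_m$. There is a psh function $u=u_{P,\kappa}$ on $\Y_m$, invariant under axial rotations, with the following properties.
\begin{enumerate}
\item $-2\leq u<0$ everywhere, and $u\leq-1$ on $B(p,\kappa)$ for each $p\in P$.
\item $|\nabla u|\leq3$ and $\|D^2u\|_{L^\infty}\lesssim1$.
\item $u\geq w$ for every psh $w\leq0$ such that $w\leq-2$ on $A$. In particular,
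\begin{equation}\label{e:decay}
|u(y)|\leq5\kappa\sum_{p\in P}|y-p|^{-1}.
\end{equation}
\item $\det Hu=0$ almost everywhere outside $A$, and $\int\det Hu\lesssim\#P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let
\[
\psi(y)=\min\Big\{0,\ \min_{p\in P}\big(\kappa^{-2}|y-p|^2-2\big)\Big\},
\]
and let $u$ be the supremum of the family $\mathcal{F}$ of psh functions $w\leq\psi$. The function $\psi$ is $3$-Lipschitz, vanishes outside $A$ and is invariant under axial rotations. Moreover $\psi-|y|^2$ is concave, being a minimum of concave functions. The family $\mathcal{F}$ contains the constant $-2$, and is closed under maxima and axial rotations.

If $w\in\mathcal{F}$, then $w(\cdot+h)-3|h|\in\mathcal{F}$. Hence $u$ is $3$-Lipschitz. By Dini's theorem it is a locally uniform limit of members of $\mathcal{F}$, so $u\in\mathcal{F}$. The function
\[
\tfrac12\big(u(\cdot+h)+u(\cdot-h)\big)-|h|^2
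\]
then belongs to $\mathcal{F}$ and is therefore at most $u$. Thus $D^2u\leq2I$ in the sense of distributions. Together with $\Delta u\geq0$, this proves (2). The strong maximum principle gives $u<0$, and the rest of (1) follows from $-2\leq u\leq\psi$.

Any $w$ as in (3) belongs to $\mathcal{F}$. By \eqref{e:fundamental} we may take $w=-5\kappa\sum_p(\kappa^2+|y-p|^2)^{-1/2}$, which gives \eqref{e:decay}.

For (4), suppose that $u$ has a second order Taylor polynomial $\Pi$ at $y_0\notin A$, and that $H\Pi$ is positive definite. Fix $\varepsilon>0$ so small that
\[
\Pi_1=\Pi+\varepsilon(\tfrac12\tau^2-|y-y_0|^2)
\]
is psh. If $\tau$ is small, then $\Pi_1<0=\psi$ on $B(y_0,\tau)$, and $\Pi_1<u$ near the boundary of this ball. Replacing $u$ by $\max\{u,\Pi_1\}$ in the ball produces a member of $\mathcal{F}$ which exceeds $u$ at $y_0$. This is impossible. Since $Hu\geq0$, we conclude that $\det Hu=0$ almost everywhere outside $A$. The integral bound now follows from (2).
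\end{proof}

\begin{proposition}\label{p:sublevel}
Let $N\geq2$, let $P\subset[-N,N]^m$ be nonempty and $1$-separated, and let $u=u_{P,\kappa}$. Then, for $0<\lambda\leq1$,
\[
\lambda^m\big|\{x\in\R^m:u(x)\leq-\lambda\}\big|\lesssim\Big(\log\frac N\lambda\Big)^m\int_{\Y_m}\det Hu .
\]
\end{proposition}

\begin{proof}
Denote the set on the left by $G$, and put $\varepsilon=\lambda/(6\sqrt m)$. Since $u$ is $3$-Lipschitz, $u\leq-\lambda/2$ on
\[
\widetilde G=\{y:(y_{11},\dots,y_{m1})\in G,\ y_{j2}^2+y_{j3}^2\leq\varepsilon^2\text{ for all }j\}.
\]
By \eqref{e:decay}, the set $\{u\leq-\lambda/8\}$ lies in $B(0,R_0)$ with $R_0=CN^m/\lambda$. Define
\[
\Theta(y)=\sum_{j=1}^m\log\frac{\varepsilon^2+y_{j2}^2+y_{j3}^2}{2R_0^2}.
\]
On $B(0,R_0)$ we have $-L\leq\Theta\leq0$ with $L\lesssim\log(N/\lambda)$. The matrix $H\Theta$ is diagonal, with positive entries $4\varepsilon^2(\varepsilon^2+y_{j2}^2+y_{j3}^2)^{-2}$. Hence $\int_{\widetilde G}\det H\Theta\geq\pi^m|G|$.

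Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\lambda/8]$ and to $1$ on $[\lambda/4,\infty)$. Put $\chi_k(\tau)=\int_0^\tau\chi_{k-1}$ and
\[
I_k=\int\chi_k(-u)\,\D\big(Hu[m-k],H\Theta[k]\big),\qquad0\leq k\leq m,
\]
where the square brackets give the number of repetitions of an argument. For $k\geq1$ the function $\chi_k$ is convex, so $H(\chi_k(-u))\geq-\chi_{k-1}(-u)Hu$. By Lemma \ref{l:parts}, the positivity of $\D$ and the bounds on $\Theta$,
\begin{align*}
I_k&=\int\Theta\,\D\big(H(\chi_k(-u)),Hu[m-k],H\Theta[k-1]\big)\\
&\leq\int(-\Theta)\chi_{k-1}(-u)\,\D\big(Hu[m-k+1],H\Theta[k-1]\big)\leq LI_{k-1}.
\end{align*}
Therefore $I_m\leq L^mI_0\leq L^m\int\det Hu$. On the other hand, $\chi_m(-u)\geq(\lambda/4)^m/m!$ on $\widetilde G$, so $I_m\gtrsim\lambda^m|G|$.
\end{proof}

\subsection{The product property}
Let $A\subset\Y_m$ be closed. A \emph{barrier for $A$} is a continuous function $w:\Y_m\to[-1,0)$ which tends to $0$ at infinity and which, outside $A$, is locally $C^{1,1}$ and satisfies $\det Hw=0$ almost everywhere. For instance, by \eqref{e:fundamental}, the function $-\min\{1,|y|^{-1}\}$ is a barrier for the unit ball.

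\begin{lemma}\label{l:comparison}
Let $u\in C^{1,1}_{\mathrm{loc}}(\Y_m)$ be psh and nonpositive, and let $w$ be a barrier for $A$. If $u\leq w$ on $A$, then $u\leq w$ everywhere.
\end{lemma}

\begin{proof}
Suppose not, and put $u_\varepsilon=u-\varepsilon(1+|y|^2)^{-1/2}$. For small $\varepsilon>0$, the function $u_\varepsilon-w$ attains a positive maximum at some $y_0\notin A$. By \eqref{e:fundamental}, there is $c>0$ such that $Hu_\varepsilon\geq7cI$ almost everywhere near $y_0$.

Jensen's lemma \cite[Lemma A.3]{CIL} implies that a $C^{1,1}$ function has nonpositive Hessian on a set of positive measure in every neighbourhood of a strict local maximum. Apply this to $u_\varepsilon-w-c|y-y_0|^2$. We obtain $Hw\geq Hu_\varepsilon-6cI\geq cI$ on a set of positive measure outside $A$, which contradicts $\det Hw=0$.
\end{proof}

\begin{proposition}\label{p:product}
Let $a$ and $b$ be barriers for $A\subset\Y_k$ and $B\subset\Y_l$. Let $u\in C^{1,1}_{\mathrm{loc}}(\Y_{k+l})$ be psh and nonpositive, with $u\leq-1$ on $A\times B$. Then
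\[
u(y,z)\leq\tfrac12\max\{a(y),b(z)\}\qquad\text{for all }(y,z)\in\Y_k\times\Y_l .
\]
\end{proposition}

\begin{proof}
Put $w(y,z)=a(y)b(z)/(a(y)+b(z))$. Then
\[
\max\{a,b\}\leq w\leq\tfrac12\max\{a,b\},
\]
so $w$ takes values in $[-1,0)$ and tends to $0$ at infinity. For $y\in A$, Lemma \ref{l:comparison} applied to $u(y,\cdot)$ gives $u(y,z)\leq b(z)$ for all $z$. Likewise $u(y,z)\leq a(y)$ for $z\in B$ and all $y$. Thus $u\leq w$ on the closed set $Z=(A\times\Y_l)\cup(\Y_k\times B)$.

By Lemma \ref{l:comparison}, it remains to show that $w$ is a barrier for $Z$. Almost everywhere outside $Z$, the chain rule gives
\[
Hw=\frac1{(a+b)^2}\begin{pmatrix}b^2Ha&0\\0&a^2Hb\end{pmatrix}-\frac{2}{(a+b)^3}\,\eta\eta^*,\qquad\eta=\begin{pmatrix}b\nabla a\\-a\nabla b\end{pmatrix}.
\]
Both $Ha$ and $Hb$ are singular, so the kernel of the block matrix has dimension at least two as a right $\mathbb{H}$-module. It therefore contains a vector $\zeta\neq0$ with $\eta^*\zeta=0$. Then $(Hw)\zeta=0$, and $\det Hw=0$.
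\end{proof}

\section{Proof of Theorem \ref{t:centring}}\label{s:centring}

\subsection{Barriers on lines and planes}
We need barriers whose sublevel sets contain many real points.

\begin{lemma}\label{l:barrier}
Let $k\in\{1,2\}$, let $N$ be sufficiently large, and let $R=\prod_{i=1}^k[-\ell_i,\ell_i]$ with $1\leq\ell_i\leq N$. Let $P\subset R$ be a $1$-separated set of $M\geq1$ points. Then there are a barrier $a$ for $A=\bigcup_{p\in P}B(p,2)\subset\Y_k$, a dyadic number $\lambda\in[N^{-6},N^{-1}]$ and a compact set $G\subset5R$ such that
\[
|G|\gtrsim M(\log N)^{-4}\qquad\text{and}\qquad a(x/\lambda)\leq-\lambda\quad\text{for }x\in G.
\]
\end{lemma}

\begin{proof}[Proof for $k=1$]
Here $H$ is the Laplacian on $\R^3$. Since $P$ is $1$-separated, the function
\[
a(y)=-\frac1\Lambda\sum_{p\in P}\min\{1,|y-p|^{-1}\}
\]
is at least $-1$ for a suitable $\Lambda\sim\log N$. It is harmonic outside $A$, so it is a barrier. Take any dyadic $\lambda\in[N^{-6},(2\Lambda N)^{-1}]$ and let $G=[-\frac M{2\Lambda},\frac M{2\Lambda}]$. Then $G\subset5R$, because $M\leq3\ell_1$. For $x\in G$ and $p\in P$ we have $\max\{1,|x/\lambda-p|\}\leq M/(\Lambda\lambda)$, and hence $a(x/\lambda)\leq-\lambda$.
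\end{proof}

\begin{proof}[Proof for $k=2$]
Let $u=u_{P,1}$ and $a=u/2$. By Proposition \ref{p:envelope}, $a$ is a barrier for $A$. We have $M\lesssim N^2$, and Proposition \ref{p:sublevel} with $\lambda=1$ gives
\begin{equation}\label{e:masslower}
\int\det Hu\gtrsim M(\log N)^{-2}.
\end{equation}

Write the points of $\Y_2$ as $(z,y)\in\R^3\times\R^3$. For each $z$, the function $u(z,\cdot)$ is subharmonic and tends to $0$ at infinity. By the Riesz representation theorem,
\[
-u(z,y)=\int\frac{\mathrm{d}\nu_z(y')}{|y-y'|},\qquad\mathrm{d}\nu_z=\frac1{4\pi}\Delta_yu(z,y)\dd y .
\]
The measure $\nu_z$ has density $O(1)$. Its mass is at most $5M$, by \eqref{e:decay} and Fatou's lemma as $|y|\to\infty$. Define
\[
\mathcal{E}(z)=-\int u(z,y)\dd\nu_z(y)=\iint\frac{\mathrm{d}\nu_z(y)\dd\nu_z(y')}{|y-y'|}.
\]
The function $u(z,\cdot)\in C_0(\R^3)$ depends continuously on $z$ in the uniform norm, and $\nu_z$ is weak-$*$ continuous in $z$. Hence $\mathcal{E}$ is continuous. By \eqref{e:decay} it tends to $0$ at infinity.

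\emph{Step 1: a lower bound for $\mathcal{E}$.} We compute $\Delta\mathcal{E}$; this is a simple relative of the energy balance in \cite{OAI2,XW}. Let $\varphi\in C_c^\infty(\R^3)$ be a function of $z$. Let $\chi_T(y)=\chi(y/T)$, where $\chi$ is smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Lemma \ref{l:parts} gives
\begin{align*}
2\int\varphi\chi_T\det Hu={}&\int u\chi_T\,\Delta\varphi\,\Delta_yu+\int u\varphi\,\Delta\chi_T\,\Delta_zu\\
&+O\Big(\int|u||\nabla\varphi||\nabla\chi_T||(Hu)_{12}|\Big).
\end{align*}
We let $T\to\infty$, allowing constants to depend on $P$ and $\varphi$ for the moment. The last two integrands are supported in $W_T=\operatorname{supp}\varphi\times\{T\leq|y|\leq2T\}$, where $|u|=O(T^{-1})$. The bound on the mass of $\nu_z$ gives $\int_{W_T}\Delta_yu=O(1)$. Since $\Delta_zu\geq0$, integration by parts against a fixed cutoff in $z$ gives $\int_{W_T}\Delta_zu=O(T^2)$. Since $|(Hu)_{12}|^2\leq\Delta_zu\,\Delta_yu$, it follows that $\int_{W_T}|(Hu)_{12}|=O(T)$. The last two terms are therefore $O(T^{-1})$, and in the limit
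\[
-2\pi\Delta\mathcal{E}=h,\qquad h(z)=\int\det Hu(z,y)\dd y,
\]
in the sense of distributions. The function $h$ is bounded, nonnegative and supported in $\{|z|\leq N+2\}$. By Liouville's theorem, $\mathcal{E}=(8\pi^2)^{-1}h*|z|^{-1}$. With \eqref{e:masslower}, this yields
\begin{equation}\label{e:energylower}
\mathcal{E}(t)\gtrsim MN^{-4}(\log N)^{-2}\qquad\text{for real }t\in[N^4,2N^4].
\end{equation}

\emph{Step 2: passing to the real axis.} Fix such a $t$. Since $u$ is invariant under axial rotations, $\nu_t$ is invariant under rotations about the real axis. Suppose that $y,y'\in\R^3$ have axial coordinates $x,x'$, distances $\tau,\tau'$ from the axis, and angular separation $\phi$ about it. With $\varrho^2=(x-x')^2+(\tau+\tau')^2$, we have
\[
|y-y'|^2=(x-x')^2+(\tau-\tau')^2+4\tau\tau'\sin^2\tfrac\phi2\geq\varrho^2\sin^2\tfrac\phi2 .
\]
Put $\varepsilon=N^{-7}$. The mean over $\phi$ of $\min\{\varepsilon^{-1},|y-y'|^{-1}\}$ is at most
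\[
C\varrho^{-1}\log(2+\varrho/\varepsilon)\lesssim\varrho^{-1}\log N+\varepsilon,
\]
as one sees by treating $\varrho\leq\varepsilon^{-2}$ and $\varrho>\varepsilon^{-2}$ separately. Also, by restricting to $|\xi-x|\leq\varrho$,
\[
\int_\R\frac{\mathrm{d}\xi}{|\xi-y||\xi-y'|}\geq\frac1{3\varrho}.
\]
The pairs with $|y-y'|\leq\varepsilon$ contribute $O(M\varepsilon^2)$ to $\mathcal{E}(t)$, because $\nu_t$ has bounded density. Integrating the last two displays against $\nu_t\times\nu_t$, we conclude that
\[
\mathcal{E}(t)\lesssim\log N\int_\R u(t,\xi)^2\dd\xi+M^2\varepsilon .
\]
The last term is $O(MN^{-5})$, which is negligible by \eqref{e:energylower}. Integration in $t$ now gives
\begin{equation}\label{e:L2lower}
\int_Su^2\gtrsim M(\log N)^{-3},\qquad S=[N^4,2N^4]\times\R\subset\R^2 .
\end{equation}

\emph{Step 3: the choice of $\lambda$ and $G$.} By \eqref{e:decay}, $|u(t,\xi)|\lesssim M/(N^4+|\xi|)\lesssim N^{-2}$ on $S$. The part of $S$ where $|u|\leq N^{-5}$ contributes at most
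\[
CN^4\int_\R\min\{N^{-5},M/|\xi|\}^2\dd\xi\lesssim M/N
\]
to \eqref{e:L2lower}. By the pigeonhole principle, there is a dyadic $\lambda\in[N^{-6},N^{-1}]$ such that
\[
G=\lambda\{x\in\R^2:u(x)\leq-2\lambda\}
\]
has measure $\gtrsim M(\log N)^{-4}$.

Finally, let $T_R=\operatorname{diag}(\ell_1,\ell_2)$. On $A$ we have $|T_R^{-1}\cdot|\leq4$, so the psh function $-10(1+|T_R^{-1}\cdot|^2)^{-1/2}$ is at most $-2$ there. By Proposition \ref{p:envelope}(3), it lies below $u$. Hence $|T_R^{-1}x|\leq5$ for $x\in G$, and $G\subset5R$.
\end{proof}

\subsection{Sufficiency}
The next proposition constructs one set which serves as a rearrangement for all planks simultaneously. For $P\subset\mathbb{Z}^n$, write $P_K=\{p\in P:\dist(p,K)\leq\sqrt n\}$.

\begin{proposition}\label{p:rearrangement}
Let $N\geq2$ and let $P\subset\mathbb{Z}^n$ be finite. There is a compact set $P^*\subset\R^n$ such that
\[
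|P^*|\lesssim(\log N)^{n+1}\#P\qquad\text{and}\qquad\#P_K\lesssim(\log N)^4|P^*\cap K^0|
\]
for every plank $K$ with shortest side in $[1,2]$ and longest side at most $N$.
\end{proposition}

\begin{proof}
We may assume that $N$ is a large integer. Divide $P$ among the cubes of a grid of side $N$. Each $P_K$ meets $O(1)$ of the pieces, so it suffices to treat each piece and take the union of the resulting sets. After a translation we may thus assume that $\emptyset\neq P\subset[0,N]^n$.

Let $u=u_{P,\kappa}$ with $\kappa=2n+3$, and define
\[
U=\bigcup_{\substack{\lambda\text{ dyadic}\\N^{-6}\leq\lambda\leq N^{-1}}}\lambda\{x\in\R^n:u(x)\leq-\lambda/2\}.
\]
By Propositions \ref{p:envelope}(4) and \ref{p:sublevel}, $|U|\lesssim(\log N)^{n+1}\#P$.

Fix $K$ with $P_K\neq\emptyset$. Its centre $x_K$ satisfies $|x_K|\lesssim N$. Let $k=1$ if $K$ is a tube, and $k=2$ otherwise. Use orthonormal coordinates $\R^n=\R^k\times\R^{n-k}$ parallel to the sides of $K$, with the long sides first; this change of coordinates preserves plurisubharmonicity. Let $R$ be the projection of $K^0$ to $\R^k$, with each half-side increased by $\sqrt n$.

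The points of $P_K-x_K$ lie within distance $2n$ of $\R^k\times\{0\}$, and their projections to $\R^k$ lie in $R$. Let $P'$ be a maximal $1$-separated subset of these projections, so that $\#P'\gtrsim\#P_K$. Apply Lemma \ref{l:barrier} to $P'$ and $R$, obtaining $A$, $a$, $\lambda$ and $G$.

Let $B$ be the unit ball of $\Y_{n-k}$, with barrier $b(z)=-\min\{1,|z|^{-1}\}$. Every point of $x_K+A\times B$ is within distance $\kappa$ of $P$, so $u\leq-1$ on this set. By Proposition \ref{p:product},
\[
u\big(x_K+(y,z)\big)\leq\tfrac12\max\{a(y),b(z)\}.
\]
(If $k=n=2$, there is no variable $z$, and we use Lemma \ref{l:comparison} instead.) In particular, $u(x_K+x/\lambda)\leq-\lambda/2$ for every $x$ in
\[
G'=G\times\{z\in\R^{n-k}:|z|\leq1\}.
\]
This says that $\lambda x_K+G'\subset U$. Since $G\subset5R$ and $\lambda|x_K|\lesssim1$, we also have $\lambda x_K+G'\subset C_0K^0$, with $C_0$ depending only on $n$. Hence
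\[
|U\cap C_0K^0|\geq|G'|\gtrsim(\log N)^{-4}\#P_K,
\]
and we may take $P^*=C_0^{-1}U$.
\end{proof}

\begin{proof}[Proof of \eqref{e:centring}]
Sort the planks into $O(\log\frac1\delta)$ classes according to the dyadic size of their shortest side. At the cost of one logarithm, and after rescaling, we may assume that all of them are as in Proposition \ref{p:rearrangement} with $N=1/\delta$. Put $\Phi=\sum c_j\mathbf{1}_{K_j}$ and $\Phi_0=\sum c_j\mathbf{1}_{K_j^0}$, and let $\Phi_0^\downarrow$ be the nonincreasing rearrangement of $\Phi_0$ on $(0,\infty)$.

Let $g\geq0$ be bounded and compactly supported. Put $g_p=\int_{p+[0,1)^n}g$ and $P^\tau=\{p\in\mathbb{Z}^n:g_p>\tau\}$; only finitely many different sets $P^\tau$ occur. Since $\int_Kg\leq\int_0^\infty\#(P^\tau)_K\dd\tau$, Proposition \ref{p:rearrangement} gives
\[
\int\Phi g\lesssim(\log N)^4\int_0^\infty\int_{(P^\tau)^*}\Phi_0\dd x\dd\tau\lesssim(\log N)^{n+5}\int_0^\infty\int_0^{\#P^\tau}\Phi_0^\downarrow(\sigma)\dd\sigma\dd\tau .
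\]
Here we used that $\int_0^{L\sigma}\Phi_0^\downarrow\leq L\int_0^\sigma\Phi_0^\downarrow$ for $L\geq1$. The last double integral is the integral of $\Phi_0^\downarrow$ against the nonincreasing rearrangement of the sequence $(g_p)$. By H\"older's inequality it is at most
\[
\|\Phi_0\|_{L^q}\|(g_p)\|_{\ell^{q'}}\leq\|\Phi_0\|_{L^q}\|g\|_{L^{q'}}.
\]
The result follows by duality.
\end{proof}

\subsection{Necessity}
We prove part (2) of Theorem \ref{t:centring}. Examples pass to higher dimensions on taking products with intervals of length $\delta$, so we work in $\R^2$ and in $\R^8$.

In $\R^2$, take $\sim\delta^{-1}$ rectangles of dimensions $1\times\delta$, with $\delta$-separated directions, whose union has area $O(1/\log\frac1\delta)$; see \cite{Keich}. By H\"older's inequality, the sum of their indicator functions has $L^q$ norm $\gtrsim(\log\frac1\delta)^{1/q'}$. The centred sum is $O(|x|^{-1})$ and supported in the unit disc, so its norm is $O(1)$ when $q<2$.

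Next, identify $\R^8$ with the space of complex Hermitian $3\times3$ matrices of trace zero, with the Hilbert--Schmidt norm. It contains the compact four-dimensional manifold
\[
Z=\{ww^*-\tfrac13I:w\in\mathbb{C}^3,\ |w|=1\},
\]
whose $\delta$-neighbourhood $Z_\delta$ has measure $\sim\delta^4$. Let $z$ run over $\sim\delta^{-4}$ unit vectors representing a maximal $\delta$-separated subset of $\mathbb{CP}^2$. The subspace $E_z=\{X:Xz=0\}$ has dimension three. Let $K_z$ be a box centred at $X_z=\frac12(I-zz^*)-\frac13I$, with three sides of length $2$ parallel to $E_z$ and five sides of length $2\delta$. (The factor $2$ is removed by a dilation.) Put $\Phi=\sum_z\mathbf{1}_{K_z}$ and $\Phi_0=\sum_z\mathbf{1}_{K_z^0}$.

The points of $Z$ with $w\perp z$ form the sphere of radius $2^{-1/2}$ about $X_z$ in $X_z+E_z$. Hence $|K_z\cap Z_\delta|\gtrsim\delta^6$, and $\int_{Z_\delta}\Phi\gtrsim\delta^2$. By H\"older's inequality,
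\[
\int\Phi^{7/4}\gtrsim\delta^{7/2}|Z_\delta|^{-3/4}\sim\delta^{1/2}.
\]

Now suppose that $X\in K_z^0$ and $|X|\sim\tau\geq\delta$. Then $|Xz|\lesssim\delta$. As $X$ has trace zero, two of its eigenvalues have modulus $\gtrsim\tau$, so $z$ is within $O(\delta/\tau)$ of the remaining eigenline. It follows that $\Phi_0(X)\lesssim\tau^{-4}$. The same bound holds trivially for $|X|\leq\tau=\delta$. Moreover, $\int_{|X|\lesssim\tau}\Phi_0\lesssim\delta^{-4}\tau^3\delta^5$. Summing over dyadic $\tau$, we find that
\[
\int\Phi_0^{7/4}\lesssim\sum_{\delta\leq\tau\lesssim1}\tau^{-3}\cdot\delta\tau^3\lesssim\delta\log\tfrac1\delta .
\]
This completes the proof of Theorem \ref{t:centring}.

\section{Estimates for velocity averages}\label{s:kinetic}

We shall use the following consequence of a covering argument. If $\sigma$ is a finite positive measure on $\R^d$, $1\leq r\leq\infty$, and $\theta$ is a dyadic number comparable to $\tau$, then
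\begin{equation}\label{e:cubes}
\|\sigma(B(\cdot,\tau))\|_{L^r}\sim\tau^{d/r}\big\|(\sigma(Q))_{Q\in\mathcal{Q}_\theta}\big\|_{\ell^r}.
\end{equation}

\subsection{Proof of Theorem \ref{t:kinetic}}
For $t>0$ we have $\rho_\delta f_\mu(x,t)=\delta^{-d}\mu(B(x/t,\delta/t))$. By \eqref{e:cubes}, and because $\mu$ is supported in $V$,
\[
\|\rho_\delta f_\mu(\cdot,t)\|_{L^q}^q\sim\delta^{-d(q-1)}\sum_{Q\in\mathcal{Q}_\theta}\mu(Q)^q\qquad\text{when }\theta\sim\min\{1,\delta/t\}.
\]
Integrating in $t$ gives the second relation in \eqref{e:kinetic}.

For the first, let $Q',Q\in\mathcal{Q}_\delta$ with $Q\cap V\neq\emptyset$. The sets $\{(x,t):0\leq t\leq1,\ |x-y-tv|\leq\delta\}$ with $(y,v)\in Q'\times Q$ are all contained in a single tube $K_{Q',Q}\subset\R^{d+1}$ of length $\sim1$ and width $\sim\delta$, parallel to $(v_Q,1)$ for some $v_Q\in Q$. Thus
\[
\rho_\delta f\leq\delta^{-d}\sum_{Q',Q}f(Q'\times Q)\mathbf{1}_{K_{Q',Q}}.
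\]
For every $v\in Q$, the centred tube $K^0_{Q',Q}$ lies in $\{|t|\leq C,\ |x-tv|\leq C\delta\}$. The corresponding centred sum is therefore at most
\[
\delta^{-d}\,\mathbf{1}_{|t|\leq C}\,\mu(\{v:|x-tv|\leq C\delta\}).
\]
By a dilation and the symmetry $(x,t)\mapsto(-x,-t)$, this function has $L^q$ norm $\sim\|\rho_\delta f_\mu\|_{L^q}$. Theorem \ref{t:centring} completes the proof.

\subsection{Proof of Theorem \ref{t:sobolev}}
For a positive measure $f$, let $m_t$ be the sequence of masses which $\rho f(\cdot,t)$ assigns to the cubes in $\mathcal{Q}_\delta$. By \eqref{e:cubes},
\begin{equation}\label{e:masses}
\|\rho_\delta f(\cdot,t)\|_{L^r}\sim\delta^{-d/r'}\|m_t\|_{\ell^r}.
\end{equation}

For (1), put $q_0=1+1/\alpha$. Suppose first that $f\geq0$, and that $h(v)=\int f(x,v)\dd x$ has norm $1$ in $L^{q_0}(\mu)$. The velocity marginal of $f$ is $h\mu$, and H\"older's inequality gives
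\[
\sum_{Q\in\mathcal{Q}_\theta}\Big(\int_Qh\dd\mu\Big)^{q_0}\leq\max_{Q\in\mathcal{Q}_\theta}\mu(Q)^{1/\alpha}\lesssim\theta .
\]
Theorem \ref{t:kinetic} and \eqref{e:masses} now show that $\|m_t\|_{L^{q_0}_t\ell^{q_0}}\lessapprox\delta^{1/q_0}$. Also $\|m_t\|_{\ell^1}\lesssim1$. With $\vartheta=\min\{1,q_0/q,q_0'/r'\}$, it follows that $\|m_t\|_{\ell^r}\lesssim\|m_t\|_{\ell^{q_0}}^\vartheta$. By H\"older's inequality in $t$,
\[
\|\rho_\delta f\|_{L^q_tL^r_x}\lessapprox\delta^{\vartheta/q_0-d/r'}=\delta^{s^*}.
\]
The kernel of the Littlewood--Paley piece of $(1-\Delta_x)^{s/2}$ at frequency $1/\delta$ is $O(\delta^{-s-d}(1+|x|/\delta)^{-d-1})$, where the low frequencies are included in the piece $\delta=\frac12$. This is dominated by a summable combination of translates of $\delta^{-s-d}\mathbf{1}_{B(0,\delta)}$. For general $f$ of norm $1$, this piece therefore contributes at most $C\delta^{-s}\|\rho_\delta|f|\|_{L^q_tL^r_x}\lessapprox\delta^{s^*-s}$ to the left-hand side of \eqref{e:sobolev}. These bounds are summable when $s<s^*$.

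For (2), consider measures $f$ obtained as the image of $\mu$ under a map $v\mapsto(y(v),v)$. First take $y=0$. For $t\leq\delta$ the whole mass lies in $O(1)$ cubes, and for every $t$ it lies in $O(\delta^{-\alpha})$ cubes. Thus
\[
\|m_t\|_{L^q_t\ell^r}\gtrsim\delta^{1/q}+\delta^{\alpha/r'}.
\]
Next let $\theta=\delta^{1/(1+\alpha)}$, and choose $J\sim\theta^{-\alpha}$ disjoint balls of radius $\theta$ centred on $\operatorname{supp}\mu$. Put $y(v)=-jv/J$ on the $j$th ball, and $y(v)=0$ elsewhere. When $|t-j/J|\leq1/J$, the particles from the $j$th ball lie in a ball of radius $\theta/J\sim\delta$. Hence $\|m_t\|_{\ell^r}\gtrsim\theta^\alpha=\delta^{\alpha/(1+\alpha)}$ for every $t\in[0,1]$. By \eqref{e:masses}, one of these two choices has $\|\rho_\delta f\|_{L^q_tL^r_x}\gtrsim\delta^{s^*}$.

Take $\varphi\in C_c^\infty(\R^d)$ with $\varphi\geq\mathbf{1}_{B(0,1)}$, and put $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$ and $\tilde f(x,v)=\varphi_\delta(x-y(v))$. Then $\varphi_\delta*\rho\tilde f\gtrsim\rho_\delta f$, while $\|(1-\Delta)^{-s/2}\varphi_\delta\|_{L^1}\lesssim\delta^s$ because $s<0$. If \eqref{e:sobolev} holds, then applying it to $\tilde f$ gives $\delta^{s^*}\lesssim\delta^s$ for all $\delta$. Hence $s\leq s^*$.

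\subsection{Proof of Theorem \ref{t:maximal}}
Let $g,h\geq0$. Choose a Borel map $y(v)$ which attains at least half of the supremum in $\mathcal{K}_\delta g(v)$, and let $f$ be the image of $h\mu$ under $v\mapsto(y(v),v)$. Then
\[
\int g\,\rho_\delta f_{h\mu}\leq\int h\,\mathcal{K}_\delta g\dd\mu\leq2\int g\,\rho_\delta f .
\]
Let $\mathbf{K}_0$ be the supremum of $\|\rho_\delta f_{h\mu}\|_{L^{p'}}$ over $h\geq0$ with $\|h\|_{L^{b'}(\mu)}\leq1$. By duality and Theorem \ref{t:kinetic},
\[
\mathbf{K}_0\leq\|\mathcal{K}_\delta\|_{L^p\to L^b(\mu)}\lessapprox\mathbf{K}_0 .
\]
For fixed $\theta$, the supremum over these $h$ of the $\ell^{p'}$ norm of $(\int_Qh\dd\mu)_{Q\in\mathcal{Q}_\theta}$ is the norm of the diagonal map $\ell^{b'}\to\ell^{p'}$ with entries $\mu(Q)^{1/b}$. This is the $\ell^m$ norm of those entries. The formula in \eqref{e:kinetic} therefore gives $\mathbf{K}\lesssim\mathbf{K}_0\lessapprox\mathbf{K}$.

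If $\mu$ is $\alpha$-dimensional and $p=b=1+\alpha$, then $(\delta/\theta)^{1/p'}\mu(Q)^{1/p}\lesssim\delta^{\alpha/p}$ for every $\theta$ and every $Q\in\mathcal{Q}_\theta$. This gives \eqref{e:frostman}.

\section{Further results and remarks}\label{s:further}

\subsection{Convex bodies and planes}
Every box in $\R^3$ is a plank. By John's theorem, a centrally symmetric convex body $K\subset\R^3$ is contained in a concentric box $\widetilde K$ with $\widetilde K^0\subset3K^0$. After a dilation, it follows that \eqref{e:centring} holds for all centrally symmetric convex bodies in $\R^3$ which contain a ball of radius $\delta$ and have diameter at most $1$.

In $\R^n$, let $\mu$ be any finite measure on the Grassmannian of two-dimensional subspaces. Attach to each subspace, measurably, a plank of dimensions $1\times1\times\delta\times\dots\times\delta$ parallel to it. The proof of \eqref{e:centring} applies unchanged to integrals of indicator functions. By the duality argument above, the maximal average over all translates of these planks has the same $L^p\to L^b(\mu)$ norm, up to logarithms, as the linear operator which averages over the centred planks.

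\subsection{Open questions}
We have not tried to optimise the power of the logarithm in \eqref{e:centring}, and the endpoint $s=s^*$ of Theorem \ref{t:sobolev} is not addressed. We do not know whether \eqref{e:centring} holds for all boxes when $4\leq n\leq7$. In our argument, the restriction to two long sides enters only through Lemma \ref{l:barrier}.

\begin{thebibliography}{99}

\bibitem{Al} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003), 1--35.

\bibitem{BT} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976), 1--44.

\bibitem{BBGL} J. Bennett, N. Bez, S. Guti\'errez, S. Lee, \emph{Estimates for the kinetic transport equation in hyperbolic Sobolev spaces}, J. Math. Pures Appl. \textbf{114} (2018), 1--28.

\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

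\bibitem{B1} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. \textbf{41} (1993), 151--157.

\bibitem{B2} Z. B\l ocki, \emph{Equilibrium measure of a product subset of $\mathbb{C}^n$}, Proc. Amer. Math. Soc. \textbf{128} (2000), 3595--3599.

\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{Dvir} Z. Dvir, \emph{On the size of Kakeya sets in finite fields}, J. Amer. Math. Soc. \textbf{22} (2009), 1093--1097.

\bibitem{Gau} A. Gauvan, \emph{Restricting directions for Kakeya sets}, arXiv:2204.01408.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem{Keich} U. Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.

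\bibitem{LCZ} H. Liu, Y. Chen, A. Zhang, \emph{Planar Kakeya averages and restricted Radon transforms with general direction measures}, arXiv:2612.50613.

\bibitem{OAI1} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, preprint proving the Euclidean local smoothing conjecture in all dimensions, October 2026; cited here through \cite{XW}.

\bibitem{OR} T. Orponen, H. Roy, \emph{Nikod\'ym maximal function with restricted directions}, arXiv:2601.19631.

\bibitem{Ven} L. Venieri, \emph{Dimension estimates for Kakeya sets defined in an axiomatic setting}, arXiv:1703.03635.

\bibitem{WZ} H. Wang, J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{XW} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

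\end{thebibliography}

\end{document}
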